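\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}

\begin{document}

\title[KPZ upper bounds for non-integrable polymers]{Spatial decorrelation and the KPZ upper bounds for non-integrable polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
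We consider the solid-on-solid directed polymer on $\Z^{1+1}$ at a fixed temperature, with arbitrary i.i.d.\ disorder having all exponential moments. For almost every tilt we prove that $\Var[\log Z_n]\le Cn^{2/3}$ and that the endpoint fluctuates on a scale at most $n^{2/3}$, with the tail exponents $3/2$ and $3$ of KPZ theory. For every tilt we prove that the spatial increments of the free energy are diffusive, and that the gradient of its covariance is comparable to the probability that two polymers lose their order. The proofs rest on an exact identity which requires no knowledge of an invariant measure. A continuum version gives $\Var[h(t,x)]\le C_\eps t^{2/3+\eps}$ for the KPZ equation with spatially smooth noise in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}

Kardar, Parisi and Zhang \cite{KPZ} proposed the equation
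\begin{equation}\label{e.kpz}
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\xi
\end{equation}
as a universal description of random growth. Its solution is the free energy of a directed polymer. In one space dimension the free energy should fluctuate on the scale $t^\chi$ and the polymer on the scale $t^\zeta$, with $\chi=1/3$ and $\zeta=2/3$, whatever the microscopic details of the model \cite{HH,HHF,KPZ}.

For space-time white noise and narrow wedge data, Gu and Pu \cite{GP} proved that $\Cov[h(t,x),h(t,0)]\sim t/x$ as $x\to\infty$ with $t$ fixed. They expressed the covariance through the overlap of two polymer paths, and they asked whether such a geometric description can explain decorrelation when $t$ and $x$ grow together.

We take up this question for models which have neither exact formulas nor an explicit invariant measure. For these models it is closely tied to the exponents. The predicted values come from the two relations $\chi=2\zeta-1$ and $2\chi=\zeta$. The first reflects curvature of the limiting free energy. The second says that the height profile is as rough as a random walk up to the correlation length, which is a statement about the spatial covariance. We prove an estimate of this kind for general disorder, and deduce the KPZ upper bounds from it.

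Our main model is the solid-on-solid polymer, an interface model of the type for which Huse and Henley \cite{HH} found the exponents numerically. Let $\omega(s,j)$, $s\ge1$, $j\in\Z$, be i.i.d.\ and non-constant, with
\[
\EE[\e^{\lambda\omega(1,0)}]<\infty\qquad\text{for all }\lambda\in\R .
\]
Fix a stiffness $J>0$. The temperature is absorbed in $\omega$ and $J$. For a tilt $\theta\in(-J,J)$ define
\begin{equation}\label{e.defZ}
Z_n^\theta(x)=\sum_{\substack{X_0=x\\X_1,\dots,X_n\in\Z}}\exp\Big(\sum_{k=1}^n\big[\omega(n+1-k,X_k)-J|X_k-X_{k-1}|\big]+\theta(X_n-X_0)\Big)
\end{equation}
and $h^\theta_n=\log Z_n^\theta$. We often drop $\theta$ from the notation. Thus $Z_n$ solves a discrete stochastic heat equation with $Z_0\equiv1$, and $h_n$ is stationary in $x$.

Let $X^x$ be a path chosen with probability proportional to its term in \eqref{e.defZ}, and write $X=X^0$. Paths from different starting points are conditionally independent given $\omega$. The symbols $\PP$, $\EE$ and $\|\cdot\|_p$ refer to the joint law of the disorder and the paths.

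By Jensen's inequality $\EE[h_n^\theta(0)]$ is superadditive in $n$. Hence
\begin{equation}\label{e.Lambda}
\Lambda(\theta):=\lim_{n\to\infty}\tfrac1n\EE[h_n^\theta(0)]=\sup_{n\ge1}\tfrac1n\EE[h_n^\theta(0)]
\end{equation}
exists, and it is a finite convex function on $(-J,J)$. We call $\theta$ \emph{regular} if there are $v,K$ such that
\begin{equation}\label{e.regular}
\Lambda(\theta+u)\le\Lambda(\theta)+vu+Ku^2\qquad\text{for all small }|u|.
\end{equation}
In that case $v=\Lambda'(\theta)$. A convex function has a second order expansion almost everywhere, so \emph{Lebesgue-almost every $\theta$ is regular}. Our main result is the following.

\begin{theorem}\label{t.main}
Let $\theta$ be regular. There is $C<\infty$ such that for all $2\le p\le n$,
\begin{equation}\label{e.main}
\|h_n(0)-n\Lambda(\theta)\|_p\le Cp^{2/3}n^{1/3},\qquad \|X_n-n\Lambda'(\theta)\|_p\le Cp^{1/3}n^{2/3}.
\end{equation}
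In particular, $\Var[\log Z_n^\theta(0)]=O(n^{2/3})$ for almost every $\theta\in(-J,J)$.
\end{theorem}

Optimizing over $p$ in Markov's inequality gives
\[
\PP\big(|h_n(0)-n\Lambda(\theta)|\ge un^{1/3}\big)\le C\e^{-cu^{3/2}},\qquad
\PP\big(|X_n-n\Lambda'(\theta)|\ge un^{2/3}\big)\le C\e^{-cu^{3}},
\]
for $0\le u\le n^{2/3}$ and $0\le u\le n^{1/3}$ respectively.

The next theorem relates decorrelation to the geometry of two paths. Put
\[
\mathcal C_n(x)=\Cov[h_n(x),h_n(0)],\qquad q_n(x)=\PP(X^x_n\le X_n^0).
\]
For $x\ge1$, $q_n(x)$ is the probability that two polymers started at distance $x$ have lost their strict order after $n$ steps. It plays the role of a coalescence probability. We write $\les$ and $\asymp$ for bounds up to constants independent of $n$ and $x$.

\begin{theorem}\label{t.cov}
Let $\theta\in(-J,J)$ be arbitrary, and let $n,x\ge1$.
\begin{itemize}
\item[(i)] We have
\[
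\mathcal C_n(x)-\mathcal C_n(x+1)\asymp q_n(x),\qquad
\Var[h_n(0)]\asymp\sum_{y\ge1}q_n(y)\le2\inf_{c\in\R}\EE|X_n-c| .
\]
\item[(ii)] We have $\Var[h_n(x)-h_n(0)]\les x$. There is $C<\infty$ such that $\Var[h_n(x)-h_n(0)]\asymp x$ whenever $n\ge C^x$.
\item[(iii)] If $\theta$ is regular, there is $c>0$ such that $0\le\mathcal C_n(x)\les n^{2/3}\exp(-cx^3/n^2)$ for $x\le n$.
\end{itemize}
\end{theorem}

So at every tilt the long-time roughness exponent is exactly $1/2$, and $2\chi\le\zeta$. The cubic exponent in (iii) is that of the Airy$_1$ covariance \cite{BBF}.

Our last result concerns \eqref{e.kpz} itself, in any dimension $d$. Let $\eta$ be a space-time white noise on $\R_+\times\R^d$, let $\phi\in C_c^\infty(\R^d)$, and put $\xi(t,x)=\int\phi(x-y)\eta(t,y)\,\dd y$. Let $h=\log Z$, where $Z$ is the It\^o solution of
\begin{equation}\label{e.she}
\partial_tZ=\tfrac12\Delta Z+Z\xi,\qquad Z(0,\cdot)=\delta_0 .
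\end{equation}

\begin{theorem}\label{t.kpz}
For every $d$, $\phi$ and $\eps>0$ there is $C<\infty$ such that for all $t\ge1$ and $x\in\R^d\setminus\{0\}$,
\begin{gather*}
\Var[h(t,0)]\le Ct^{2/3+\eps},\qquad \Var[h(t,x)-h(t,0)]\le Ct^\eps|x|,\\
|\Cov[h(t,x),h(t,0)]|\le Ct^\eps\Big(\frac{t^2}{|x|^2}+\frac t{|x|}\Big).
\end{gather*}
The polymer $X$ from $(0,0)$ to $(t,0)$ satisfies $\|X_s\|_2\le Ct^\eps s^{2/3}$ for $1\le s\le t$.
\end{theorem}

Hence $\chi\le1/3$ and $\zeta\le2/3$ at every noise strength. The main interest is in $d\ge2$, where paths are not ordered. The two terms in the covariance bound correspond to the $x^{-2}$ decay of the Airy$_2$ process and to the $t/x$ decay of \cite{GP}.

\subsection{Context and discussion}

The exponents $1/3$ and $2/3$ have been established for models with an explicit stationary measure. Examples are Hammersley's process \cite{CG}, exponential last passage percolation \cite{BCS}, the log-gamma polymer \cite{Sep}, the KPZ equation with white noise \cite{BQS}, and certain interacting diffusions \cite{LNS}. Tail bounds of the right order can be obtained in the same framework \cite{EJS}. In all these models the stationary profile is a random walk or a Brownian motion, so its diffusivity is known from the start.

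For general disorder, diffusivity of the profile has been a conjecture. See \cite{BK}, and \cite{AK} for an approach through negative correlations. The variance bounds in the literature are far from $n^{2/3}$. The method of Benjamini, Kalai and Schramm \cite{BKS} gives $n/\log n$ for lattice polymers \cite{AZ} and $t/\log t$ for the KPZ equation with smooth noise \cite{GK}. The classical bound on the wandering exponent is $3/4$ \cite{NP,Mej}. A bound $n^{1-\eps}$, for some $\eps>0$, was recently obtained for rotationally invariant first passage percolation by Basu, Sidoravicius and Sly \cite{BSS} and by Armstrong and Bou-Rabee \cite{AB}. We know of no earlier proof of the bound $n^{2/3}$ for a lattice polymer with general disorder, even under a curvature hypothesis.

Our approach is as follows. We cut the system at an intermediate time and shift the profile at the cut by one lattice unit, one site after another. Along this path of profiles, the free energies seen from $x$ and from $0$ trace a curve in the plane, and we integrate a one-form along it. At time $0$ the integral vanishes. At time $n$ its mean gives the gradient of the covariance. Moving the cut across a row of disorder does not change the mean, because the row is i.i.d. Moving it across a step of the walk adds a sum of integrals over small triangles. These all have the same sign, and each is comparable on average to the probability that the two polymers first meet at that place. Such probabilities add up to at most one.

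Some parts of the argument are borrowed. The passage from diffusive increments to the exponents, by comparing nearby tilts, is adapted from \cite{CG,BCS,Sep}. Working at a point where convexity supplies curvature goes back to Newman and Piza \cite{NP}. The Gaussian integration by parts in Lemma~\ref{l.ibp} is modelled on the one which Gu and Quastel \cite{GQ} used to prove invariance of white noise. For the integrable O'Connell--Yor polymer, correlations of the free energy are related to coalescence in \cite{RSZZ}.

Three questions remain open. We do not prove lower bounds matching Theorem~\ref{t.main}. We do not prove that a prescribed tilt, such as $\theta=0$, is regular. Finally, our estimate of the triangles uses that $Z_n(x+1)/Z_n(x)$ is bounded, so it does not cover the nearest-neighbour walk.

\subsection*{Organization of the paper}
Section~\ref{s.pre} sets up the transfer operators. Theorems~\ref{t.main}, \ref{t.cov} and \ref{t.kpz} are proved in Sections~\ref{s.main}, \ref{s.cov} and \ref{s.kpz}. A maximal inequality is recorded in Appendix~\ref{s.app}.

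\section{Preliminaries}\label{s.pre}

In Sections~\ref{s.pre}--\ref{s.cov} the tilt ranges over a fixed compact subset of $(-J,J)$. Implicit constants may depend on this set, on $J$ and on the law of $\omega$.

The lemmas of this section, Proposition~\ref{p.key} and Lemma~\ref{l.meet} will be proved for \emph{bounded} $\omega$. The constants will depend on its law only through upper bounds on the exponential moments and a lower bound on $\inf_{y}\EE|\e^{\omega}-y|$. Proposition~\ref{p.key} and Lemma~\ref{l.meet} then follow in general by truncating $\omega$ at $\pm M$. Indeed, for fixed $n$ the free energies and the polymer measures converge almost surely as $M\to\infty$, and all exponential moments of $|h_n(x)|$ are bounded uniformly in $M$.

Put $a=\e^{\theta-J}$, $b=\e^{-\theta-J}$ and $w_s(j)=(1-ab)\e^{\omega(s,j)}$. On bounded sequences define
\[
Uf(j)=\sum_{k\ge0}a^kf(j+k),\qquad Vf(j)=\sum_{k\ge0}b^kf(j-k),\qquad D_sf(j)=w_s(j)f(j).
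\]
Then $U^{-1}g(j)=g(j)-ag(j+1)$ and $V^{-1}g(j)=g(j)-bg(j-1)$. Since
\[
(1-ab)UVf(j)=\sum_{k\in\Z}\e^{-J|k|+\theta k}f(j+k),
\]
we have
\begin{equation}\label{e.product}
Z_n=(UVD_n)(UVD_{n-1})\cdots(UVD_1)\mathbf 1 .
\end{equation}
Call a positive sequence $f$ \emph{slow} if $|\log f(j+1)-\log f(j)|\le2J$ for all $j$. The operators $U$ and $V$ preserve slowness. The rows and columns of $UV$ are slow, so each $Z_s$ is slow.

Fix $n,x\ge1$, and write
\[
\Delta_x=h_n(x)-h_n(0),\qquad \Pi=Z_n(x)Z_n(0).
\]
A \emph{cut} divides the $3n$ factors in \eqref{e.product} into a left and a right part, either of which may be empty. At a given cut, let $f$ be the right part applied to $\mathbf 1$. Let $B_1$ and $B_0$ be the rows $x$ and $0$ of the left part. Thus $Z_n(x)=B_1\cdot f$ and $Z_n(0)=B_0\cdot f$. For bounded $\omega$, the sequence $f$ is bounded away from $0$ and $\infty$, and $B_0,B_1$ decay exponentially. All sums below therefore converge absolutely.

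The $2\times2$ minors of $U$, $V$ and $D_s$ are nonnegative. By the Cauchy--Binet formula,
\begin{equation}\label{e.tp}
B_0(i)B_1(j)-B_0(j)B_1(i)\ge0\qquad\text{for }i<j .
\end{equation}
To each cut we attach the number
\begin{equation}\label{e.m}
m=\frac1\Pi\sum_{i,j}\sgn(j-i)B_0(i)f(i)B_1(j)f(j)=\sum_{i<j}\psi(i,j),
\end{equation}
where $\psi(i,j)=[B_0(i)B_1(j)-B_0(j)B_1(i)]f(i)f(j)/\Pi\ge0$.

By a \emph{layer} we mean one of the $2n$ factors $L\in\{U,V\}$ in \eqref{e.product}. When a layer is fixed, $f,B_0,B_1$ refer to the cut on its right, and $g,A_0,A_1$ denote the same objects for the cut on its left. Thus $g=Lf$ and $B_i=A_iL$. Put
\begin{gather*}
W(r)=B_0(r)B_1(r+1)-B_0(r+1)B_1(r),\\
\nu(r)=\begin{cases}bW(r),&L=V,\\ aW(r-1),&L=U,\end{cases}
\qquad\qquad \kappa(r)=\frac{\nu(r)g(r)^2}{\Pi}\ge0 .
\end{gather*}
One may think of $\kappa(r)$ as the probability that the two polymers first meet at site $r$ of this layer. We only need the following sum rule.

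\begin{lemma}\label{l.sum}
Let $Q(x)=\PP(X^x_n=X^0_n\,|\,\omega)+2\PP(X^x_n<X^0_n\,|\,\omega)$. Then
\begin{equation}\label{e.sum}
\sum_{\rm layers}\ \sum_{r\in\Z}\kappa(r)=Q(x)\le1 ,
\end{equation}
and $m\ge1-Q(x)$ at every cut.
\end{lemma}

\begin{proof}
At the leftmost cut $m=1$. At the rightmost cut $m=1-Q(x)$, which is therefore nonnegative. Crossing a factor $D_s$ does not change $m$. So it is enough to show that $m_{\rm left}-m_{\rm right}=\sum_r\kappa(r)$ for each layer.

Let $L=V$, so that $g(j)=f(j)+bg(j-1)$ and $B_i(j)=A_i(j)+bB_i(j+1)$. With $t_i(j)=B_i(j)g(j)$ and $c_i(j)=bB_i(j+1)g(j)$, we have
\[
A_i(j)g(j)=t_i(j)-c_i(j),\qquad B_i(j)f(j)=t_i(j)-c_i(j-1).
\]
Insert these in \eqref{e.m}. The terms $t_0t_1$ and $c_0c_1$ contribute equally at the two cuts. Since $\sgn(k+1)-\sgn(k)=1_{\{k=0\}}+1_{\{k=-1\}}$, the mixed terms give
\[
\Pi\,(m_{\rm left}-m_{\rm right})=\sum_j\Big(c_1(j)[t_0(j)+t_0(j+1)]-c_0(j)[t_1(j)+t_1(j+1)]\Big).
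\]
Here $c_1(j)t_0(j+1)=c_0(j)t_1(j+1)$, and what remains is $\sum_jbW(j)g(j)^2$. The case $L=U$ follows by reflecting $j\mapsto-j$ and exchanging the indices $0$ and $1$.
\end{proof}

For any $c\in\R$, the event $X^x_n\le X^0_n$ forces $X^x_n-x-c\le-x/2$ or $X^0_n-c\ge x/2$. By stationarity,
\begin{equation}\label{e.qtail}
q_n(x)\le\EE[Q(x)]\le2q_n(x),\qquad q_n(x)\le\PP(|X_n-c|\ge x/2).
\end{equation}

We will often average over a single row of disorder. Fix $s$. Let $\EE_s$ be the expectation over $w_s$ with the other rows frozen. For any quantity $Y$, let $Y^\circ$ be its value when $w_s\equiv1$. Call a positive variable $Y$ \emph{tame} if $\EE_s[Y^k]\le C_k$ for every $k\in\Z$, with deterministic constants of the kind fixed above. Products, quotients, maxima and averages of tame variables are tame, and $\EE_s[Y]\asymp1$ if $Y$ is tame.

\begin{lemma}\label{l.tame}
Let $Y=\sum_jc_jw_s(j)$, where the $c_j\ge0$ do not depend on $w_s$ and $0<\sum_jc_j<\infty$. Then $Y/Y^\circ$ is tame.
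\end{lemma}

\begin{proof}
The ratio is a convex combination of the $w_s(j)$, and $z\mapsto z^k$ is convex on $(0,\infty)$ for every $k\in\Z$.
\end{proof}

\section{Fluctuation bounds: proof of Theorem \ref{t.main}}\label{s.main}

\subsection{The key estimate}

All our lattice results come from the following proposition.

\begin{proposition}\label{p.key}
Let $\Psi\in C^2(\R)$ be such that $\Psi''>0$ and $\log\Psi''$ is $1$-Lipschitz. Then, uniformly in $n,x\ge1$ and in $\Psi$,
\begin{equation}\label{e.key}
\EE[\Psi(\Delta_{x+1})]-\EE[\Psi(\Delta_x)]\asymp\EE[\Psi''(\Delta_x)Q(x)].
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. A line integral at each cut.}
Consider the convex set of bounded real sequences $u$ with $B_0\cdot u>0$ and $B_1\cdot u>0$. On this set put
\[
F_i(u)=\log(B_i\cdot u),\qquad \alpha=\Psi'(F_1-F_0)\,\dd F_1 .
\]
Write $[u,\tilde u]$ for the integral of the one-form $\alpha$ along the segment from $u$ to $\tilde u$. The form on the right of any factor in \eqref{e.product} is the pullback, under that factor, of the form on its left.

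For $r\in\Z$, let $S_r$ delete the entry at $r$ and close the gap from the right:
\[
S_rf(j)=\begin{cases}f(j),&j<r,\\ f(j+1),&j\ge r.\end{cases}
\]
The sequences $S_{r+1}f$ and $S_rf$ differ only at $r$, where they equal $f(r)$ and $f(r+1)$. Define
\[
I=\sum_{r\in\Z}[S_{r+1}f,S_rf].
\]
At the rightmost cut $f=\mathbf 1$, so $I=0$. At the leftmost cut $f=Z_n$, $F_1(u)=\log u(x)$ and $F_0(u)=\log u(0)$. There only $r=x$ contributes, and $F_0=h_n(0)$ on that segment because $x\ge1$. Hence
\begin{equation}\label{e.top}
I=\Psi(\Delta_{x+1})-\Psi(\Delta_x)\qquad\text{at the leftmost cut.}
\end{equation}

\emph{Step 2. Crossing a row of disorder.}
We claim that $\EE[I]$ is the same on the two sides of $D_s$. Write $f=Z_{s-1}$ and $w=w_s$, and fix $r$. For a sequence $y=(y(j))_{j\ne r}$ and $z>0$, consider the segment on which the entry at $r$ moves from $f(r)$ to $z$, the other entries being given by $y$. Let $N(y,z)$ be the integral along this segment of the form on the left of $D_s$. The function $N$ does not depend on $w$.

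The $r$-th term of $I$ equals
\begin{align*}
N\big(y,w(r+1)f(r+1)\big)-N\big(y,w(r)f(r)\big)&\qquad\text{on the left of }D_s,\\
N\big(\tilde y,w(r)f(r+1)\big)-N\big(\tilde y,w(r)f(r)\big)&\qquad\text{on the right of }D_s .
\end{align*}
Here $y(j)=\tilde y(j)=w(j)f(j)$ for $j<r$, while for $j>r$
\[
y(j)=w(j+1)f(j+1),\qquad \tilde y(j)=w(j)f(j+1).
\]
Under $\EE_s$ the sequences $y$ and $\tilde y$ have the same law. In each of the four terms, the weight in the second argument is independent of the first argument. The two lines therefore have the same expectation, and the claim follows by summing over $r$.

\emph{Step 3. Crossing a layer.}
Fix a layer $L$. We work with the form on its right, and put
\[
u_r=S_rf,\qquad \tilde u_r=L^{-1}S_rg,\qquad \gamma_r=g(r+1)-g(r).
\]
Since $B_i\cdot\tilde u_r=A_i\cdot S_rg>0$, the form is defined on the convex hull of these points. We have $I_{\rm right}=\sum_r[u_{r+1},u_r]$ and $I_{\rm left}=\sum_r[\tilde u_{r+1},\tilde u_r]$.

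Let $e_j$ be the coordinate vectors. The formulas for $V^{-1}$ and $U^{-1}$ give
\begin{equation}\label{e.vertices}
\begin{aligned}
\tilde u_{r+1}&=u_{r+1}+b\gamma_re_{r+1},&\qquad \tilde u_r&=u_{r+1}+\gamma_re_r&&\qquad\text{if }L=V,\\
\tilde u_{r+1}&=u_r-\gamma_re_r,&\qquad \tilde u_r&=u_r-a\gamma_re_{r-1}&&\qquad\text{if }L=U.
\end{aligned}
\end{equation}
For example, when $L=V$ the entries of $\tilde u_r$ are $f(j)$ for $j<r$ and $f(j+1)$ for $j>r$, and the entry at $r$ is
\[
g(r+1)-bg(r-1)=f(r)+\gamma_r=f(r+1)+b\gamma_{r-1}.
\]
By \eqref{e.vertices} and the decay of $B_1$, the sequence $[u_r,\tilde u_r]$ is summable. Telescoping gives $I_{\rm left}-I_{\rm right}=\sum_rH(r)$, where
\[
H(r)=[u_{r+1},\tilde u_{r+1}]+[\tilde u_{r+1},\tilde u_r]+[\tilde u_r,u_r]+[u_r,u_{r+1}].
\]

The vector $u_r-u_{r+1}$ is a multiple of $e_r$, so three of the four corners of this loop are collinear. The loop thus reduces to the boundary of a triangle $T_r$.
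\begin{itemize}
\item If $L=V$, use the coordinates $(z_r,z_{r+1})$ centered at $u_{r+1}$. The boundary runs through $(0,0)$, $(0,b\gamma_r)$, $(\gamma_r,0)$, and the area is $b\gamma_r^2/2$.
\item If $L=U$, use the coordinates $(z_{r-1},z_r)$ centered at $u_r$. The boundary runs through $(0,0)$, $(0,-\gamma_r)$, $(-a\gamma_r,0)$, and the area is $a\gamma_r^2/2$.
\end{itemize}
In both cases the orientation is clockwise, \emph{whatever the sign of $\gamma_r$}. On a plane with coordinates $(z_j,z_{j+1})$,
\[
\dd\alpha=\Psi''(F_1-F_0)\,\dd F_1\wedge\dd F_0=-\Psi''(F_1-F_0)\e^{-F_1-F_0}W(j)\,\dd z_j\wedge\dd z_{j+1}.
\]
Green's theorem now yields
\begin{equation}\label{e.H}
H(r)=\tfrac12\gamma_r^2\,\nu(r)\operatorname*{avg}_{T_r}\big[\Psi''(F_1-F_0)\e^{-F_1-F_0}\big]\ge0,
\end{equation}
where the average is over uniform barycentric coordinates. Together with \eqref{e.top} and Step 2, this proves the exact identity
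\begin{equation}\label{e.exact}
\EE[\Psi(\Delta_{x+1})]-\EE[\Psi(\Delta_x)]=\sum_{\rm layers}\ \sum_{r\in\Z}\EE[H(r)].
\end{equation}

\emph{Step 4. The upper bound.}
Consider one of the two layers in the group $UVD_s$. The rows $A_i,B_i$, and hence $\nu$, do not depend on $w_s$. The entries of $f$ and $g$ are nonnegative linear combinations of the $w_s(j)$, and $f^\circ$ and $g^\circ$ are slow.

Fix barycentric coordinates in $T_r$. At the corresponding point, $\e^{F_i}$ is a convex combination of the numbers $B_i\cdot S_jf$ and $A_i\cdot S_jg$ with $j\in\{r,r+1\}$. By slowness, $(\e^{F_i})^\circ$ is within a factor $\e^{2J}$ of $B_i\cdot f^\circ=A_i\cdot g^\circ$. Lemma~\ref{l.tame} shows that
\[
\frac{\e^{F_1}}{Z_n(x)^\circ},\quad\frac{\e^{F_0}}{Z_n(0)^\circ},\quad\frac{Z_n(x)}{Z_n(x)^\circ},\quad\frac{Z_n(0)}{Z_n(0)^\circ},\quad\frac{g(r)}{g^\circ(r)},\quad\frac{g(r+1)}{g^\circ(r)}
\]
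are tame. Since $\log\Psi''$ is $1$-Lipschitz, so are $\Psi''(F_1-F_0)/\Psi''(\Delta_x^\circ)$ and $\Psi''(\Delta_x)/\Psi''(\Delta_x^\circ)$. Consequently
\begin{equation}\label{e.kappa}
\EE_s[\Psi''(\Delta_x)\kappa(r)]\asymp\Psi''(\Delta_x^\circ)\kappa^\circ(r),
\end{equation}
and $H(r)=\Psi''(\Delta_x^\circ)\kappa^\circ(r)\,(\gamma_r/g^\circ(r))^2\,Y$ with $Y$ tame. Now $|\gamma_r|\le g(r)+g(r+1)$, and $(\EE_s|\gamma_r|)^2\le\EE_s[\gamma_r^2Y]\,\EE_s[Y^{-1}]$. Hence
\begin{equation}\label{e.Hbounds}
\Big(\frac{\EE_s|\gamma_r|}{g^\circ(r)}\Big)^2\Psi''(\Delta_x^\circ)\kappa^\circ(r)\les\EE_s[H(r)]\les\Psi''(\Delta_x^\circ)\kappa^\circ(r).
\end{equation}
The upper bound in \eqref{e.key} follows from \eqref{e.exact}, \eqref{e.Hbounds}, \eqref{e.kappa} and \eqref{e.sum}.

\emph{Step 5. The lower bound.}
We use subscripts to distinguish the two layers in $UVD_s$. For the layer $V$,
\[
\gamma_r=w_s(r+1)f^\circ(r+1)-(1-b)g(r),
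\]
and $g(r)$ does not involve $w_s(r+1)$. Since $\omega$ is non-constant, $\EE_s|\gamma_r|\gtrsim f^\circ(r+1)$. Also
\[
\EE_s|\gamma_r|\ge|\EE_s\gamma_r|\gtrsim|f^\circ(r+1)-(1-b)g^\circ(r)|.
\]
These two bounds give $\EE_s|\gamma_r|\gtrsim g^\circ(r)$. By \eqref{e.Hbounds},
\begin{equation}\label{e.lowV}
\Psi''(\Delta_x^\circ)\kappa_V^\circ(r)\les\EE_s[H_V(r)].
\end{equation}

For the layer $U$ we have $\gamma_r=(1-a)g_U(r+1)-g_V(r)$. Taking $\EE_s$ and using slowness, we get
\[
g_U^\circ(r)\les\EE_s|\gamma_r|+g_V^\circ(r-1).
\]
Let $A_0,A_1$ be the rows at the cut between $U$ and $V$. By \eqref{e.tp},
\[
W_V(j)=\sum_{k\ge0}b^k\big[A_0(j)A_1(j+1+k)-A_0(j+1+k)A_1(j)\big]\ge W_U(j).
\]
Therefore $\kappa_U^\circ(r)\les(\EE_s|\gamma_r|/g_U^\circ(r))^2\kappa_U^\circ(r)+\kappa_V^\circ(r-1)$. By \eqref{e.Hbounds} and \eqref{e.lowV},
\begin{equation}\label{e.lowU}
\Psi''(\Delta_x^\circ)\kappa_U^\circ(r)\les\EE_s[H_U(r)]+\EE_s[H_V(r-1)].
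\end{equation}
Sum \eqref{e.lowV} and \eqref{e.lowU} over $r$ and $s$. With \eqref{e.kappa}, \eqref{e.sum} and \eqref{e.exact}, this gives the lower bound in \eqref{e.key}.
\end{proof}

\subsection{Moment bounds}

The first consequence bounds the fluctuations of the height by those of the endpoint.

\begin{lemma}\label{l.mom}
Uniformly in $n\ge1$, $p\ge2$, $x\in\Z$ and $c\in\R$,
\begin{align}
\|h_n(x)-h_n(0)\|_p^2&\les p^2+p|x|,\label{e.incr}\\
\|h_n(0)-\EE[h_n(0)]\|_p^2&\les p^2+p\|X_n-c\|_p .\label{e.height}
\end{align}
\end{lemma}

\begin{proof}
Take $\Psi(z)=(p+|z|)^p-p^p|z|$. This is a $C^2$ function with $\Psi''(z)=p(p-1)(p+|z|)^{p-2}$, so Proposition~\ref{p.key} applies. Since $(1+|z|/p)^p\ge(1+|z|/2)^2\ge2|z|$, we have $\Psi(z)\ge\frac12(p+|z|)^p$.

Put $M_x=\EE[\Psi(\Delta_x)]$ for $x\ge1$. By \eqref{e.key} and H\"older's inequality,
\[
M_{x+1}-M_x\les p^2M_x^{1-2/p}\|Q(x)\|_{p/2}.
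\]
By concavity, $M_{x+1}^{2/p}-M_x^{2/p}\les p\|Q(x)\|_{p/2}$. As $|\Delta_1|\le2J$, we obtain
\begin{equation}\label{e.Qsum}
\|\Delta_x\|_p^2\les p^2+p\sum_{1\le y<x}\|Q(y)\|_{p/2}.
\end{equation}
Now $Q\le1$ gives \eqref{e.incr} for $x\ge1$, and stationarity gives it for negative $x$.

Let $\ell=\|X_n-c\|_p$. By $Q\le1$, \eqref{e.qtail} and Markov's inequality,
\[
\|Q(y)\|_{p/2}\le\EE[Q(y)]^{2/p}\le\min(1,8\ell^2/y^2).
\]
So the right side of \eqref{e.Qsum} is $\les p^2+p\ell$ for every $x$. By the ergodic theorem, $\EE[h_n(0)]-h_n(0)$ is the $L^p$ limit of $\frac1N\sum_{x=1}^N\Delta_x$. This proves \eqref{e.height}.
\end{proof}

The second consequence is a converse to the inequality $\EE[h_n^\theta(0)]\le n\Lambda(\theta)$.

\begin{lemma}\label{l.mean}
Let $0<\delta\le1$ and $\theta\pm\delta\in(-J,J)$. For all $n\ge1$ and $c\in\R$,
\[
n\Lambda(\theta)\le\EE\Big[\max_\pm\big(h_n^{\theta\pm\delta}(0)\mp\delta c\big)\Big]+\frac C\delta .
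\]
\end{lemma}

\begin{proof}
For $N\ge0$ put
\[
\Xi=\sup_{y\in\Z}\big(h^\theta_N(y)-h^\theta_N(\lfloor c\rfloor)-\delta|y-\lfloor c\rfloor|\big).
\]
By \eqref{e.incr} with $p=4$ and Lemma~\ref{l.max}, $\EE[\Xi]\les1/\delta$ uniformly in $N$.

Write $Z^\theta_{N+n}(0)=\sum_yB(y)Z^\theta_N(y)$, where $B$ is built from the rows $N+1,\dots,N+n$ of the disorder. The pair $\sum_yB(y)\e^{\pm\delta y}$ has the same law as the pair $Z_n^{\theta\pm\delta}(0)$. Moreover,
\[
Z_N^\theta(y)\le Z^\theta_N(\lfloor c\rfloor)\,\e^{\Xi+1}\big(\e^{\delta(y-c)}+\e^{-\delta(y-c)}\big).
\]
Hence $\EE[h^\theta_{N+n}(0)]-\EE[h^\theta_N(0)]$ is at most the right side in the lemma. Average over $N=0,n,\dots,kn$ and let $k\to\infty$.
\end{proof}

\subsection{Comparison of nearby tilts}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Choose $\delta_0\in(0,1]$ so that $[\theta-4\delta_0,\theta+4\delta_0]\subset(-J,J)$ and \eqref{e.regular} holds for $|u|\le4\delta_0$. Constants may now depend on $\delta_0$, $v$ and $K$. Fix $2\le p\le n$, and define
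\begin{gather*}
G(u)=h_n^{\theta+u}(0)-n\Lambda(\theta)-nvu,\qquad \bar G(u)=\EE[G(u)],\\
\sigma(\delta)=\sup_{|u|\le\delta}\|G(u)-\bar G(u)\|_p .
\end{gather*}
Put $\delta_*=\delta_0(p/n)^{1/3}$ and let $\delta\in[\delta_*,\delta_0]$. Then $p/\delta\les n\delta^2$, and so also $p+1/\delta\les n\delta^2$.

The function $\bar G$ is convex. By \eqref{e.Lambda} and \eqref{e.regular}, $\bar G\le16Kn\delta^2$ on $[-4\delta,4\delta]$. Lemma~\ref{l.mean} with $c=nv$ provides $u_0\in\{-\delta,\delta\}$ with $\bar G(u_0)\ge-2\sigma(\delta)-C/\delta$. For $|u|\le2\delta$, convexity gives $\bar G(u)\ge2\bar G(u_0)-\bar G(2u_0-u)$. It follows that
\begin{equation}\label{e.Gbound}
\sup_{|u|\le2\delta}\|G(u)\|_p\les\sigma(2\delta)+n\delta^2 .
\end{equation}

Let $|u|\le\delta$, and let $X$ be the polymer with tilt $\theta+u$. Then
\[
\EE\big[\e^{\pm\delta(X_n-nv)}\,\big|\,\omega\big]=\e^{G(u\pm\delta)-G(u)} .
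\]
So $\pm\delta(X_n-nv)-G(u\pm\delta)+G(u)$ exceeds $z\ge0$ with probability at most $\e^{-z}$, and its positive part has $L^p$ norm at most $p$. By \eqref{e.Gbound},
\begin{equation}\label{e.Xbound}
\delta\|X_n-nv\|_p\les\sigma(2\delta)+n\delta^2 .
\end{equation}

Insert \eqref{e.Xbound} in \eqref{e.height}, at the tilt $\theta+u$, and take the supremum over $|u|\le\delta$. This gives
\[
\sigma(\delta)^2\les n\delta^2\big(\sigma(2\delta)+n\delta^2\big).
\]
In terms of $\tau(\delta)=\sigma(\delta)/(n\delta^2)$, we have shown that
\[
\tau(\delta)^2\le C_1\big(1+\tau(2\delta)\big)\qquad\text{for }\delta_*\le\delta\le\delta_0 .
\]

To start the iteration, note that $\EE[Z_n(0)]\le C^n$ for the tilts in question. Keeping only the constant path, we also get $\EE[Z_n(0)^{-1}]\le C^n$. Hence $\|h_n(0)\|_p\les n+p\les n$, and so $\tau\le C_2$ on $[\delta_0,2\delta_0]$. Choose $M\ge C_2$ with $M^2\ge C_1(1+M)$. By downward induction over dyadic ranges, $\tau\le M$ on $[\delta_*,2\delta_0]$.

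Finally, take $\delta=\delta_*$ and $u=0$ in \eqref{e.Gbound} and \eqref{e.Xbound}. We get $\|G(0)\|_p\les n\delta_*^2$ and $\|X_n-nv\|_p\les n\delta_*$, which is \eqref{e.main}.
\end{proof}

\section{Spatial decorrelation: proof of Theorem \ref{t.cov}}\label{s.cov}

For the lower bound on the increments, we need to know that two polymers meet if they are given enough time.

\begin{lemma}\label{l.meet}
There is $C<\infty$ such that $\EE[Q(x)]\ge1/2$ whenever $x\ge1$ and $n\ge C^x$.
\end{lemma}

\begin{proof}
Suppose that $\EE[Q(x)]<1/2$. Fix $s\le n$, and consider the layer $V$ in $UVD_s$ and the cut on its right. By Lemma~\ref{l.sum}, $\EE\sum_{i<j}\psi(i,j)>1/2$.

The sum $\sum_{i<j}(j-i)\psi(i,j)$ is the difference of the quenched mean positions of the two polymers at this cut. Its expectation equals $x$ by stationarity. Therefore
\[
\EE\sum_{0<j-i\le4x}\psi(i,j)\ge\tfrac14 .
\]

At this cut $B_0$ and $f^\circ$ are slow, and $f^\circ\le g^\circ$. Also
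\[
B_0(i)B_1(j)-B_0(j)B_1(i)=\sum_{r=i}^{j-1}\frac{B_0(i)B_0(j)}{B_0(r)B_0(r+1)}W(r).
\]
Hence $\psi^\circ(i,j)\le C_1^x\sum_{r=i}^{j-1}\kappa^\circ(r)$ for $0<j-i\le4x$. By Lemma~\ref{l.tame}, $\EE_s[\psi]\asymp\psi^\circ$ and $\EE_s[\kappa]\asymp\kappa^\circ$. It follows that $\EE\sum_r\kappa(r)\ge C_2^{-x}$ for this layer. Summing over $s$ and using \eqref{e.sum}, we find $n<C_2^x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cov}]
(i) By stationarity, $\EE[\Delta_x^2]=2\mathcal C_n(0)-2\mathcal C_n(x)$. Proposition~\ref{p.key} with $\Psi(z)=z^2/2$, together with \eqref{e.qtail}, gives the first claim. The sequence $h_n(\cdot)$ is a square integrable factor of an i.i.d.\ field, so $\mathcal C_n(x)\to0$ as $x\to\infty$. Thus
\begin{equation}\label{e.covsum}
\mathcal C_n(x)\asymp\sum_{y\ge x}q_n(y)\qquad\text{for }x\ge1 .
\end{equation}

By slowness, the quenched laws of $X^1_n$ and $X^0_n$ are within a factor $\e^{4J}$ of each other. So $q_n(1)\ge\frac12\e^{-4J}$. Since $0\le\mathcal C_n(0)-\mathcal C_n(1)\le2J^2$, we conclude that $\mathcal C_n(0)\asymp\sum_{y\ge1}q_n(y)$. The last inequality in (i) follows by summing \eqref{e.qtail}.

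(ii) We have $\EE[\Delta_1^2]\le4J^2$ and $4\EE[\Delta_1^2]\ge\EE[\Delta_2^2]\gtrsim q_n(1)\gtrsim1$. By (i),
\[
\EE[\Delta_x^2]\asymp1+\sum_{1\le y<x}q_n(y).
\]
The right side is at most $x$. If $n\ge C^x$, it is at least $x/4$ by Lemma~\ref{l.meet} and \eqref{e.qtail}.

(iii) Nonnegativity follows from \eqref{e.covsum}. Let $A\ge2$ be a large constant. For $x\le An^{2/3}$ the upper bound follows from $\mathcal C_n(x)\le\mathcal C_n(0)\les n^{2/3}$.

For $An^{2/3}\le x\le n$, take $p=2x^3/(A^3n^2)$, which lies in $[2,n]$. If $A$ is large enough, Theorem~\ref{t.main} gives $2\|X_n-nv\|_p\le x/\e$. By \eqref{e.qtail}, $q_n(y)\le\e^{-p}(x/y)^2$ for $y\ge x$. Then \eqref{e.covsum} yields
\[
\mathcal C_n(x)\les x\e^{-p}\les n^{2/3}\e^{-p/2}.\qedhere
\]
\end{proof}

\section{The KPZ equation in dimension $d$: proof of Theorem \ref{t.kpz}}\label{s.kpz}

The notation in this section is independent of that in Sections~\ref{s.pre}--\ref{s.cov}. Constants may depend on $d$, $\phi$, $p$ and $\eps$.

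Let $R(x)=\int\phi(x+y)\phi(y)\,\dd y$. This function is smooth and even, and it vanishes for $|x|>r_0$, say. Let $p_t$ be the heat kernel and $\G(t,x;s,y)$ the Green's function of \eqref{e.she}. Put $\bar\G(t,x;s,y)=\G(t,x;s,y)/p_{t-s}(x-y)$. By the Feynman--Kac formula, $\bar\G(t,x;s,y)$ is the mean of
\[
\exp\Big(\int_s^t\xi(r,X_r)\,\dd r-\tfrac12R(0)(t-s)\Big)
\]
over the Brownian bridge $X$ from $(s,y)$ to $(t,x)$. Jensen's inequality gives
\begin{equation}\label{e.Gmom}
\EE[\bar\G(t,x;s,y)^k]\le\e^{k(k-1)R(0)(t-s)/2}\qquad\text{for }k\in\Z .
\end{equation}
Let $\bar h(t,x)=\log\bar\G(t,x;0,0)=h(t,x)-\log p_t(x)$. By shear invariance of the noise, $\bar h(t,\cdot)$ is stationary. By time reversal, $\log\bar\G(t,x;s,\cdot)$ has the same law as $\bar h(t-s,\cdot)$.

Fix $t$. Let $X^x$ be the polymer from $(0,0)$ to $(t,x)$. Its quenched density at time $s$ is $\rho_s^x(y)=\G(t,x;s,y)Z(s,y)/Z(t,x)$. Put
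\[
\Delta_x=\bar h(t,x)-\bar h(t,0),\qquad k_s(x)=\iint\nabla R(z-z')\rho_s^x(z)\rho_s^0(z')\,\dd z\,\dd z' .
\]
The following lemma replaces \eqref{e.exact}.

\begin{lemma}\label{l.ibp}
For every polynomial $\Psi$,
\[
\nabla_x\EE[\Psi(\Delta_x)]=-\EE\Big[\Psi''(\Delta_x)\int_0^t\frac st\,k_s(x)\,\dd s\Big].
\]
\end{lemma}

\begin{proof}
For a continuous path $X$ put
\[
H(X)=\int_0^t\xi(s,X_s)\,\dd s-\tfrac12R(0)t,\qquad N(X)=\int_0^t\frac st\nabla\xi(s,X_s)\,\dd s .
\]
For fixed paths these are jointly Gaussian, and
\[
c(X,\tilde X):=\Cov[N(X),H(\tilde X)]=\int_0^t\frac st\nabla R(X_s-\tilde X_s)\,\dd s
\]
is antisymmetric in $(X,\tilde X)$. The bridge to $x$ is the bridge to $0$ plus $sx/t$. So the left side in the lemma is the mean, over the bridge $X$ to $x$, of
\[
\EE\big[N(X)\,\e^{H(X)}\,\e^{-\bar h(t,x)}\,\Psi'\big(\bar h(t,x)-\bar h(t,0)\big)\big].
\]

We integrate by parts in $N(X)$ for each fixed $X$; see \cite[Section 1.2]{Nua}. This and the exchanges of integrals are justified by \eqref{e.Gmom}, and by the bound $\sqrt{R(0)t}$ on the norm of the Malliavin derivative of $\bar h(t,\cdot)$.

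There are four terms. The one from $\e^{H(X)}$ contains $c(X,X)=0$. After averaging over $X$, the two from $\bar h(t,x)$ contain the quenched mean of $c$ over two independent copies of $X^x$, which is zero by antisymmetry. The one from $\bar h(t,0)$ is the right side in the lemma.
\end{proof}

There is no ordering of paths when $d\ge2$. In place of Lemma~\ref{l.sum} we use the $L^1$ contraction of an antisymmetric two-particle density.

\begin{lemma}\label{l.contract}
For every integer $p\ge2$, uniformly in $t>0$ and $x\in\R^d$,
\[
\EE\Big[\Big(\int_0^t|k_s(x)|\,\dd s\Big)^p\Big]\les1+t .
\]
\end{lemma}

\begin{proof}
Since $k_s$ is bounded, we may assume $t>4$ and restrict to $s\in[2,t-2]$. Put
\[
\psi_s(z,z')=\rho_s^x(z)\rho_s^0(z')-\rho_s^x(z')\rho_s^0(z),\qquad m(s)=\|\psi_s\|_{L^1}\le2 .
\]
As $\nabla R$ is odd, $k_s=\frac12\iint\nabla R(z-z')\psi_s(z,z')\,\dd z\,\dd z'$.

Read backwards in time, $X^x$ and $X^0$ are Markov processes with the same transition densities. From time $s+1$ to time $s-1$ this density is
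\[
P(u,y)=\G(s+1,u;s-1,y)Z(s-1,y)/Z(s+1,u).
\]
Define a measure and a function on $(\R^d)^4$ by
\[
\dd\mu_s=|\psi_{s+1}(u,u')|P(u,y)P(u',y')\,\dd u\,\dd u'\,\dd y\,\dd y',\qquad
\Theta=1\wedge\frac{P(u,y')P(u',y)}{P(u,y)P(u',y')} .
\]
By antisymmetry,
\[
\psi_{s-1}(y,y')=\tfrac12\iint\psi_{s+1}(u,u')\big[P(u,y)P(u',y')-P(u,y')P(u',y)\big]\,\dd u\,\dd u' .
\]
Using $|A-B|=A+B-2(A\wedge B)$, we get $m(s-1)\le m(s+1)-\int\Theta\,\dd\mu_s$. Hence
\begin{equation}\label{e.budget}
\int_2^{t-2}\!\!\int\Theta\,\dd\mu_s\,\dd s\le4 .
\end{equation}

Let $\Phi(u,u',y,y')$ be the quenched mean of $|\nabla R(z-z')|$, where $z$ and $z'$ are the positions at time $s$ of independent polymers from $(s-1,y)$ to $(s+1,u)$ and from $(s-1,y')$ to $(s+1,u')$. Then $|k_s|\le\int\Phi\,\dd\mu_s$. We now compare $\Phi$ with $\Theta$.

Put $Y=\frac12(u-u'+y-y')$, and first suppose that there is no noise in $[s-1,s+1]$. Then $z-z'$ is Gaussian with mean $Y$ and identity covariance, so
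\[
\Phi\les\e^{-|Y|^2/2+r_0|Y|}\les\e^{-(1-1/p)|Y|^2/2},\qquad
\Theta=1\wedge\e^{-(u-u')\cdot(y-y')/2}\ge\e^{-|Y|^2/2}.
\]
The noise multiplies $\Phi$, and the ratio in $\Theta$, by products of factors $\bar\G^{\pm1}$, or by averages of such products over deterministic probability measures. These factors involve only the time interval $[s-1,s+1]$. By \eqref{e.Gmom},
\begin{equation}\label{e.PhiTheta}
\Phi\le\Gamma\,\Theta^{1-1/p},
\end{equation}
where $\Gamma=\Gamma_s(u,u',y,y')$ depends only on the noise in this interval and has all moments bounded uniformly in its arguments.

Let $\pi_x$ be the quenched law of $(X^x_{s+1},X^x_{s-1})$. Grouping the variables as $(u,y)$ and $(u',y')$, we have $\mu_s\le\pi_x\otimes\pi_0+\pi_0\otimes\pi_x$. Write $\bar\G=\bar\G(s+1,u;s-1,y)$. Then
\[
\pi_x=\frac{\bar\G\,\tilde\pi_x}{\int\bar\G\,\dd\tilde\pi_x}\le\Big(\int\bar\G^{-1}\,\dd\tilde\pi_x\Big)\bar\G\,\tilde\pi_x ,
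\]
where $\tilde\pi_x$ is a probability measure determined by the noise outside $[s-1,s+1]$. Condition on that noise. H\"older's inequality and \eqref{e.Gmom} give $\EE\int\Gamma^p\,\dd\mu_s\les1$.

Finally, by \eqref{e.PhiTheta}, H\"older's inequality and \eqref{e.budget},
\[
\Big(\int_2^{t-2}|k_s|\,\dd s\Big)^p\le4^{p-1}\int_2^{t-2}\!\!\int\Gamma^p\,\dd\mu_s\,\dd s .
\]
The expectation of the right side is $\les t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.kpz}]
Let $t\ge1$ and $\eps>0$.

\emph{Step 1. Increments.}
Lemma~\ref{l.contract}, applied with a large exponent, shows that for every $p$
\begin{equation}\label{e.kbound}
\sup_x\Big\|\int_0^t|k_s(x)|\,\dd s\Big\|_p\les t^\eps .
\end{equation}
Take $\Psi(z)=z^p$ with $p$ even in Lemma~\ref{l.ibp}, and integrate along the segment from $0$ to $x$. By H\"older's inequality, $M=\sup_{0\le\lambda\le1}\|\Delta_{\lambda x}\|_p$ satisfies $M^p\les t^\eps|x|M^{p-2}$. The same argument applies at every earlier time. Hence
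\begin{equation}\label{e.cincr}
\|\bar h(s,x)-\bar h(s,y)\|_p^2\les t^\eps|x-y|\qquad\text{for }0<s\le t .
\end{equation}

\emph{Step 2. The position of the polymer.}
Let $0<s<t$ and $\sigma^2=s(t-s)/t$. The quenched density of $\hat X=X^x_s-sx/t$ is proportional to $\exp(G(z)-|z|^2/(2\sigma^2))$, where
\[
G(z)=\bar h(s,sx/t+z)+\log\bar\G(t,x;s,sx/t+z).
\]
Put $\Xi=\sup_z\big(|G(z)-G(0)|-|z|^2/(4\sigma^2)\big)$. By \eqref{e.cincr} and Lemma~\ref{l.max}, $\|\Xi\|_p\les t^\eps\sigma^{2/3}$ for every $p$. Moreover,
\[
\EE\big[\e^{|\hat X|^2/(8\sigma^2)}\,\big|\,\xi\big]\le\e^{2\Xi}\,\frac{\int\e^{-|z|^2/(8\sigma^2)}\,\dd z}{\int\e^{-3|z|^2/(4\sigma^2)}\,\dd z}\les\e^{2\Xi}.
\]
So $|\hat X|^2/(8\sigma^2)-2\Xi$ has a uniform exponential upper tail. As $\sigma^2\le s$, we get for every $p$
\begin{equation}\label{e.cwander}
\|X_s^x-sx/t\|_p\les t^\eps(s^{1/2}+s^{2/3}).
\end{equation}

\emph{Step 3. Covariance and variance.}
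Let $\mathcal C(y)=\Cov[h(t,y),h(t,0)]$. Lemma~\ref{l.ibp} with $\Psi(z)=z^2/2$ gives
\begin{equation}\label{e.gradC}
|\nabla\mathcal C(y)|\le\int_0^t\frac st\,\EE|k_s(y)|\,\dd s .
\end{equation}
For $y\ne0$ put $v=|y|/t$ and
\[
\tau=\frac{2r_0}v+\Big(\frac{t^{2\eps}}v\Big)^2+\Big(\frac{t^{2\eps}}v\Big)^3 .
\]
By \eqref{e.kbound} and the boundedness of $k_s$, the times $s\le\tau$ contribute at most $Ct^{\eps-1}\min(\tau,\tau^2)$ to \eqref{e.gradC}.

For $s\ge\tau$, the event $|X^y_s-X^0_s|\le r_0$ forces one of the two polymers to deviate from its straight line by at least $sv/4$. By \eqref{e.cwander} and the choice of $\tau$,
\[
\EE|k_s(y)|\les\Big(\frac{t^\eps(s^{1/2}+s^{2/3})}{sv}\Big)^p\les t^{-\eps p}\Big(\frac\tau s\Big)^{p/3}.
\]
Take $p\ge\max(9,1/\eps)$. These times then contribute at most
\[
Ct^{-2}\int_{\tau\wedge t}^t\tau^3s^{-2}\,\dd s\le Ct^{-1}\min(\tau,\tau^2).
\]
Using the bound $\tau$ when $v\le1$ and the bound $\tau^2$ when $v\ge1$, we obtain
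\[
|\nabla\mathcal C(y)|\les t^{13\eps}\Big(\frac{t^2}{|y|^3}+\frac t{|y|^2}\Big).
\]

The shears $(s,z)\mapsto(s,z+sy/t)$ act on $L^2([0,t]\times\R^d)$ by isometries which tend weakly to zero as $|y|\to\infty$. By the Wiener chaos expansion, $\mathcal C(y)\to0$. Integrating along the ray from $x$ to infinity gives
\[
|\mathcal C(x)|\les t^{13\eps}\Big(\frac{t^2}{|x|^2}+\frac t{|x|}\Big).
\]
Finally, choose $|x|=t^{2/3}$. By \eqref{e.cincr},
\[
\Var[h(t,0)]=\mathcal C(x)+\tfrac12\EE[\Delta_x^2]\les t^{2/3+13\eps}.
\]
Since $\eps$ is arbitrary, the last two bounds together with \eqref{e.cincr} and \eqref{e.cwander} prove the theorem.
\end{proof}

\appendix

\section{A maximal inequality}\label{s.app}

\begin{lemma}\label{l.max}
Let $G$ be a random field on $\Z$ (with $d=1$), or a continuous random field on $\R^d$. Suppose that $\|G(x)-G(y)\|_p\le A|x-y|^{1/2}$ for some $p>2d$ and all $x,y$. For $\beta\in\{1,2\}$ and $\lambda>0$ put
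\[
\Xi=\sup_x\big(|G(x)-G(0)|-\lambda|x|^\beta\big),\qquad u_0=(A^{2\beta}/\lambda)^{1/(2\beta-1)}.
\]
Then $\PP(\Xi>uu_0)\le C_{p,d}\,u^{-p/2}$ for all $u\ge1$.
\end{lemma}

\begin{proof}
Let $M(r)=\sup_{|x|\le r}|G(x)-G(0)|$. In a dyadic chaining, level $k$ consists of at most $C2^{kd}$ increments, each with $L^p$ norm at most $CA(2^{-k}r)^{1/2}$. Since $p>2d$, we get $\|M(r)\|_p\le CA\sqrt r$.

Define $r_*$ by $A\sqrt{r_*}=\lambda r_*^\beta$. The common value is $u_0$. If $\Xi>uu_0$, then $M(2^kur_*)>2^{k-1}uu_0$ for some $k\ge0$. By Markov's inequality, this has probability at most $C\sum_{k\ge0}(2^ku)^{-p/2}$.
\end{proof}

\end{document}
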